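\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cleveref}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hord}{\operatorname{hord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem}{Finiteness Problem}

\title{Differential operators on cones over smooth cubic surfaces}
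\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
    We prove that the ring of differential operators on the affine cone over any smooth complex cubic surface is not finitely generated and is neither left nor right Noetherian.
    These cones are isolated rational hypersurface singularities of dimension three.
    Sending a tangent line to its third point of intersection with the surface fibers a blow-up of the projectivized tangent bundle in polar curves, and this fibration determines which twisted symmetric tensors exist.
    We show that the extremal tensors are never symbols of operators, while all tensors a bounded distance away from them are.
    As applications, we obtain isolated Gorenstein canonical singularities with non-Noetherian rings of differential operators in every dimension at least three, and an explicit derivation whose kernel is not finitely generated.
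\end{abstract}
\maketitle

\section{Introduction}

The ring of differential operators on a smooth affine complex variety is finitely generated, Noetherian, and simple, and much of the theory of $D$-modules rests on these facts.
On a singular variety each of them can fail.
This paper concerns the first two.
\begin{problem}
    Let $R$ be the coordinate ring of a normal affine variety over $\C$, and let $D(R)$ be its ring of differential operators in the sense of Grothendieck.
    For which singularities is $D(R)$ a finitely generated $\C$-algebra, and for which is it Noetherian?
\end{problem}

Both properties hold for quotients of affine space by finite linear groups \cite{Kan77, Lev81}, for invariant rings of tori \cite{Mus87}, and for the classical rings of invariants treated in \cite{LS89}.
In the other direction, Bernstein, Gel'fand, and Gel'fand \cite{BGG72} showed in 1972 that all three properties fail for the cone $x^3+y^3+z^3=0$, and Vigu\'e \cite{Vig74} showed that finite generation also fails for cones over smooth plane curves of higher degree.
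None of these cones has rational singularities.
Levasseur and Stafford \cite{LS89} asked whether $D(R)$ is simple when $R$ is Gorenstein with rational singularities.

The first homogeneous hypersurface on which to test such expectations, after the quadrics, is the cubic cone in four variables.
Mallory \cite{Mal21} proved that its ring of differential operators is not simple.
To our knowledge, the Finiteness Problem for this cone has remained open.
We settle it for every smooth cubic surface.

\begin{thm}\label{thm:main}
    Let $f\in\C[x_0,x_1,x_2,x_3]$ define a smooth cubic surface $S\subset\PP^3$, and let $R=\C[x_0,x_1,x_2,x_3]/(f)$.
    Then $D(R)$ is not a finitely generated $\C$-algebra, and it is neither left nor right Noetherian.
    If $R_\m$ is the local ring at the vertex, then $D(R_\m)$ is likewise neither left nor right Noetherian.
\end{thm}

For Gorenstein rational singularities, one cannot expect such behavior in lower dimension.
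In dimension two they are analytically quotients $\C^2/G$ by finite groups, and these quotients are among the positive cases above.

Theorem~\ref{thm:main} follows from a comparison between the degree and the order of an operator.
Write $D=D(R)$, let $D_k$ be the space of operators raising degrees by $k$, and let $\theta=\sum x_i\,\partial/\partial x_i$ be the Euler operator.
An element $P\in D_k$ induces a differential operator $\O_S(\lambda)\to\O_S(\lambda+k)$ for each $\lambda\in\Z$.
We call the largest of their orders the \textit{horizontal order} of $P$.

\begin{thm}\label{thm:orders}
    In the setting of Theorem~\ref{thm:main}, the following hold.
    \begin{enumerate}
        \item[(I)] $D_k=0$ for $k<0$, and $D_0=\C[\theta]$.
        \item[(II)] For $k\geq1$, every element of $D_k$ has horizontal order at most $3k-1$.
        \item[(III)] For $k\geq 1$, some element of $D_k$ has horizontal order exactly $3k-3$.
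    \end{enumerate}
\end{thm}

Thus the ratio of horizontal order to degree has supremum $3$, and the supremum is not attained.
The same estimates apply to the commutative algebra of symbols, which has an elementary description.

\begin{cor}\label{cor:kernel}
    In the setting of Theorem~\ref{thm:main}, the kernel of the locally nilpotent derivation
    \[
        \sum_{i=0}^3\frac{\partial f}{\partial x_i}\frac{\partial}{\partial a_i}
    \]
    of $R[a_0,a_1,a_2,a_3]$ is not a finitely generated $\C$-algebra.
    This kernel is the ring of regular functions on the cotangent bundle of the smooth locus of $\spec R$.
\end{cor}

They also give isolated examples in all higher dimensions.

\begin{cor}\label{cor:higher}
    For every $N\geq3$, there is an $N$-dimensional normal affine variety with a single singular point, which is Gorenstein and canonical, whose ring of differential operators is not finitely generated and is neither left nor right Noetherian.
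\end{cor}

The closest earlier work concerns symmetric tensors on $S$.
Hsiao \cite{Hsi15} related operators of negative degree on a cone to bigness of the tangent bundle of its base.
Mallory \cite{Mal21} combined this with the vanishing of $H^0(S,\sym^mT_S)$ for $m>0$, which follows from \cite{BO08}, and H\"oring, Liu, and Shao \cite{HLS22} proved that $T_S$ is not pseudoeffective.
Part (I) of Theorem~\ref{thm:orders} is a consequence of that vanishing, and we include it for completeness.

Parts (II) and (III) require the exact range in which $\sym^mT_S(k)$ has sections, together with control over which sections come from operators.
For the range, we adapt a technique of Contreras, Cummings, Riedl, and Torres \cite[Section 3]{CCRT26}.
They find the effective cone of the projectivized logarithmic tangent bundle of a plane curve from the two projections of a polar hypersurface in $\PP^2\times\PP^2$.
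Here the polar hypersurface lies in $S\times S$, and its second projection is the residual point map familiar from the classical proof that cubics are unirational.
The principle that an unattained boundary ray prevents finite generation goes back to Rees \cite{Ree58} and Zariski \cite{Zar62}, and the obstruction behind (II) is a two-dimensional counterpart of the one in \cite{BGG72, Vig74}.
Our argument is specific to cubic surfaces.
It does not decide the Finiteness Problem for cones over surfaces of higher degree or over hypersurfaces of higher dimension.

The paper is organized in the following way.
\Cref{sec:operators} introduces horizontal order and gives the criterion we use to rule out finite generation.
\Cref{sec:geometry} constructs the fibration in polar curves and determines when $\sym^mT_S(k)$ has sections.
\Cref{sec:obstruction} proves Theorem~\ref{thm:orders}(II) by a residue computation on a polar curve.
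\Cref{sec:lifting} proves Theorem~\ref{thm:orders}(III) and deduces Theorem~\ref{thm:main}.
The two corollaries are proved in \Cref{sec:examples}.

\section{Homogeneous Differential Operators}\label{sec:operators}
Let $S\subset\PP^N$ be a smooth projectively normal variety of positive dimension, with homogeneous coordinate ring $R$.
Let $U$ be the complement of the vertex in $\spec R$, and let $q:U\to S$ be the projection.
Differential operators localize, and $H^0(U,\O_U)=R$ by normality.
Hence $D=D(R)$ is the ring of global differential operators on the smooth variety $U$.
The scaling action of $\Gm$ gives the grading $D=\bigoplus_k D_k$.

Let $V_i=\{x_i\neq0\}\subset S$.
The function $x_i$ identifies $q^{-1}(V_i)$ with $V_i\times\Gm$, and an operator $P$ of degree $k$ on this open set is uniquely a finite sum
\[
    P=x_i^k\sum_{a\geq0}Q_{i,a}\,\theta^a,
\]
where the $Q_{i,a}$ are differential operators on $V_i$.
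Put $Q_i(\lambda)=\sum_a\lambda^aQ_{i,a}$.
Then
\begin{equation}\label{eq:local action}
    P(x_i^\lambda u)=x_i^{\lambda+k}\,Q_i(\lambda)u
\end{equation}
for every $\lambda\in\Z$ and every local function $u$ on $V_i$.

To compare two charts, set $h=x_j/x_i$ and $\delta(Q)=h^{-1}[Q,h]$.
The map $\delta$ lowers order by at least one, and $h^{-1}Qh=Q+\delta(Q)$.
Therefore \eqref{eq:local action} gives an identity of polynomials in $\lambda$,
\begin{equation}\label{eq:transition}
    h^kQ_j(\lambda)=h^{-\lambda}Q_i(\lambda)h^\lambda=\sum_{s\geq0}\binom{\lambda}{s}\delta^s\big(Q_i(\lambda)\big).
\end{equation}
We write $\sigma_n(Q)\in\sym^nT_S$ for the symbol of an operator $Q$ of order at most $n$.
For a 1-form $\alpha$, we write $\iota_\alpha$ for the derivation of $\sym T_S$ that extends pairing with $\alpha$.
With this notation,
\begin{equation}\label{eq:symbol delta}
    \sigma_{n-1}(\delta Q)=\iota_{d\log h}\,\sigma_n(Q).
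\end{equation}

\begin{defn}
    The \textit{horizontal order} of $P$ is $\hord P=\max_a\ord Q_{i,a}$.
    If $\hord P\leq n$, the \textit{horizontal symbol} of $P$ in order $n$ is
    \[
        x_i^k\sum_a\lambda^a\sigma_n(Q_{i,a})\ \in\ \sym^nT_S(k)\otimes\C[\lambda].
    \]
\end{defn}

By \eqref{eq:transition}, neither notion depends on $i$, and by \eqref{eq:local action} the first agrees with the definition in the introduction.
In particular,
\begin{equation}\label{eq:subadditive}
    \hord(PP')\leq\hord P+\hord P'.
\end{equation}
The usual order of $P$ is $\max_a(a+\ord Q_{i,a})$.
If it is at most $n$, then the horizontal symbol in order $n$ is constant in $\lambda$.
In that case it is the restriction of the usual symbol, a function on $T^*U$, to the subbundle
\[
    q^*\Omega_S=\{\mu=0\}\subset T^*U,
\]
where $\mu$ denotes the symbol of $\theta$.

\subsection{The Case of Cubic Surfaces}
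From now on $S\subset\PP^3$ is a smooth cubic surface with equation $f$ and hyperplane class $H$, so that $K_S=-H$ and $H^2=3$.
All of our negative results come from the following criterion.

\begin{lemma}\label{lemma:criterion}
    Let $\mathcal{B}=\bigoplus_{k\geq0}\mathcal{B}_k$ be a graded $\C$-algebra with an increasing filtration by subspaces $F^n$ such that $F^nF^{n'}\subseteq F^{n+n'}$.
    Assume that $\mathcal{B}_0\subseteq F^0$ and that
    \[
        \mathcal{B}_k\subseteq F^{3k-1}\qquad\text{and}\qquad\mathcal{B}_k\not\subseteq F^{3k-4}\qquad\text{for all }k\geq1.
    \]
    Then $\mathcal{B}$ is not a finitely generated algebra, and $\mathcal{B}_+=\bigoplus_{k>0}\mathcal{B}_k$ is finitely generated neither as a left ideal nor as a right ideal.
\end{lemma}
\begin{proof}
    If any of the three finiteness statements held, then $\mathcal{B}$ would be generated as an algebra by $\mathcal{B}_0,\dots,\mathcal{B}_d$ for some $d$.
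    For the two statements about ideals, this follows by choosing homogeneous generators and inducting on the degree.
    Take $k>3d$.
    A product of homogeneous generators having total degree $k$ contains at least four factors of positive degree, so it lies in $F^{3k-4}$.
    Such products span $\mathcal{B}_k$, which is a contradiction.
\end{proof}

\section{Geometry of the Space of Tangent Lines}\label{sec:geometry}
Let $\pi:X_1=\PP T_S\to S$ be the bundle of tangent directions.
It is the closed subvariety of the point--line flag variety of $\PP^3$ consisting of the pairs $(x,L)$ with $L$ tangent to $S$ at $x$.
We define the line bundle $\Lambda$ and the class $\zeta$ by the tautological sequence
\[
    0\longrightarrow\Lambda\longrightarrow\pi^*T_S\longrightarrow\O(\zeta)\longrightarrow0,
\]
and we keep the name $H$ for the pullback of the hyperplane class.
For $m\geq0$ we have $\pi_*\O(m\zeta)=\sym^mT_S$, with no higher direct images.
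Moreover,
\begin{equation}\label{eq:numbers}
    K_{X_1}=-2\zeta,\qquad \zeta^2\cdot H=3,\qquad \zeta\cdot H^2=3,\qquad H^3=0.
\end{equation}

The pairs with $L\subset S$ form a disjoint union $Z$ of 27 smooth rational curves.
Let $Y\to X_1$ be the blow-up of $Z$, and let $p:Y\to S$ be its composition with $\pi$.
The exceptional divisor $E$ is a disjoint union of components $E_\ell$, one over each line $\ell\subset S$.
For $(x,L)\notin Z$, the intersection $L\cap S$ is a divisor $2x+y$ on $L$, and we call $y$ the \textit{residual point}.

\begin{prop}\label{prop:residual}
    The residual point defines a morphism $\rho:Y\to S$ with $\rho(E_\ell)\subseteq\ell$.
    The classes
    \[
        A=\zeta+H\qquad\text{and}\qquad B=3\zeta+H-E
    \]
    are globally generated on $Y$, and they satisfy $\O(B)=\rho^*\O_S(1)$ and $K_Y=A-B$.
\end{prop}
\begin{proof}
    Let $\U\subset\O_{X_1}^4$ be the rank 2 subbundle whose fiber at $(x,L)$ is the affine cone over $L$.
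    Since $\det T_S=\O(H)$, we have $\Lambda=\O(H-\zeta)$, and the Euler sequence of $L$ becomes
    \begin{equation}\label{seq:U}
        0\longrightarrow\O(-H)\longrightarrow\U\longrightarrow\O(-\zeta)\longrightarrow0.
    \end{equation}
    Thus $\O(A)=\det\U^\vee$ is globally generated.

    The subbundle $\O(\zeta)\subset\U^\vee$ consists of the linear forms on $L$ vanishing at $x$.
    Because $L$ is tangent at $x$, the restriction of $f$ is a section $r$ of the subbundle $\U^\vee(2\zeta)\subset\sym^3\U^\vee$.
    The zero scheme of $r$ is the preimage in $X_1$ of the Fano scheme of lines on $S$, which consists of 27 reduced points \cite[Chapter 6]{EH16}.
    The preimage of these points in the flag variety is reduced and is contained in $X_1$.
    So the zero scheme of $r$ is exactly $Z$.

    The isomorphism $\U^\vee\cong\U(\zeta+H)$ takes a nonzero linear form to a generator of its kernel.
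    It turns $r$ into a map $\O(-3\zeta-H)\to\U$ whose image away from $Z$ is the residual point.
    On $Y$, dividing by the equation of $E$ gives a subbundle
    \[
        \O(-B)\subset\U\subset\O_Y^4.
    \]
    This subbundle defines $\rho$, and the image of a point over $(x,L)$ lies on $L$.
    Finally, $K_Y=-2\zeta+E=A-B$.
\end{proof}

The map $(p,\rho)$ sends $Y$ into the hypersurface of $S\times S$ given by
\[
    y_0\frac{\partial f}{\partial x_0}(x)+\dots+y_3\frac{\partial f}{\partial x_3}(x)=0.
\]
For fixed $y$, this equation cuts out the \textit{polar curve} $C_y\subset S$, the set of points whose tangent plane contains $y$.

\begin{lemma}\label{lemma:fiber}
    The morphism $\rho$ is surjective.
    For general $y\in S$, the fiber $\Gamma=\rho^{-1}(y)$ is a smooth projective curve, and $\nu=p|_\Gamma:\Gamma\to S$ has the following properties.
    \begin{enumerate}
        \item[(a)] The bundle $\O(3\zeta+H)$ is trivial on $\Gamma$, and $H\cdot\Gamma=6$, $\zeta\cdot\Gamma=-2$.
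        \item[(b)] The preimage $\nu^{-1}(y)$ consists of two points $c_1,c_2$.
        At each of them, $d\nu$ is injective with image $\Lambda$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Using \eqref{eq:numbers} and $E^2\cdot H=-Z\cdot H=-27$, we find
    \[
        B^2\cdot H=9\cdot3+6\cdot3-27=18.
    \]
    Hence $\rho$ is surjective, and its general fiber is a smooth curve.
    Numerically $B^2=3\Gamma$, so $H\cdot\Gamma=6$.
    A general $y$ lies on no line of $S$, so $\Gamma$ is disjoint from $E$ and $\O(3\zeta+H)|_\Gamma=\O(B)|_\Gamma$ is trivial.
    This proves (a).

    For (b), choose affine coordinates centered at $y$ in which $S$ is the graph of an analytic function $g(u,v)=g_2(u,v)+(\text{higher order terms})$.
    The Gauss map of $S$ is finite, so the quadratic form $g_2$ is nondegenerate for general $y$.
    The polar curve has local equation
    \[
        ug_u+vg_v-g=g_2+(\text{higher order terms})=0,
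    \]
    and therefore has an ordinary node at $y$.
    Over a point $x\neq y$ of $C_y$ there is exactly one point of $\Gamma$, given by the line through $x$ and $y$.
    Over $y$ there are two, given by the lines $g_2=0$ in the tangent plane.
    Thus $\nu$ is the normalization of $C_y$, and it is an immersion at $c_1$ and $c_2$.
    Away from these points $\Lambda$ is the direction of the secant to $y$.
    By continuity, at $c_1$ and $c_2$ it is the tangent direction of the corresponding branch.
\end{proof}

\begin{thm}\label{thm:cone}
    Let $m\geq0$ and $k\in\Z$.
    Then $H^0(S,\sym^mT_S(k))\neq0$ if and only if $m\leq3k$.
\end{thm}
\begin{proof}
    If $m\zeta+kH$ is effective, then it has nonnegative intersection with $B^2$, because $B$ is nef.
    By Lemma~\ref{lemma:fiber}(a), this says that $6k-2m\geq0$.

    For the converse, it is enough to see that $n\zeta+H$ is effective for $n=0,1,2,3$.
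    The case $n=0$ is clear, and the cases $n=1,3$ follow from Proposition~\ref{prop:residual}.
    For $n=2$, the dual of \eqref{seq:U} maps $r$ to a section of $\O(2\zeta+H)$.
    This section is nonzero wherever the residual point differs from $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}(I)]
    A nonzero $P\in D_k$ has a nonzero horizontal symbol in order $\hord P$.
    Theorem~\ref{thm:cone} then gives
    \begin{equation}\label{ineq:weak}
        0\leq\hord P\leq3k.
    \end{equation}
    In particular $k\geq0$.
    If $k=0$, then $P$ is a polynomial in $\theta$ with coefficients in $H^0(S,\O_S)=\C$.
\end{proof}

\section{An Obstruction on the Boundary Ray}\label{sec:obstruction}
In this section we show that the upper bound in \eqref{ineq:weak} is strict when $k\geq1$.
The obstruction is the contraction of a tensor with the class in $H^1(S,\Omega_S)$ of the cocycle $d\log(x_j/x_i)$.
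We detect it by restricting to a general fiber of $\rho$.

\begin{prop}\label{prop:obstruction}
    Let $k\geq1$ and $m=3k$, and let $\sigma\in H^0(S,\sym^mT_S(k))$ be nonzero.
    Then there are no sections $\tau_i\in H^0(V_i,\sym^{m-1}T_S(k))$ such that
    \begin{equation}\label{eq:coboundary}
        \tau_j-\tau_i=\iota_{d\log(x_j/x_i)}\,\sigma\qquad\text{for all }i,j.
    \end{equation}
\end{prop}
\begin{proof}
    Suppose that such sections exist.
    We will use them to construct a meromorphic 1-form on a smooth projective curve whose residues do not sum to zero.

    Take a general point $y=[y_0:y_1:y_2:y_3]\in S$, and use the notation of Lemma~\ref{lemma:fiber}.
    Put $\mathcal{N}=\O(\zeta)|_\Gamma=\nu^*T_S/\Lambda$, and denote by a bar the maps $\nu^*\sym^nT_S(k)\to\mathcal{N}^n(k)$.
    By generality, all the $y_i$ are nonzero, and none of $\overline{\sigma},x_0,\dots,x_3$ vanishes on a component of $\Gamma$.
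    The bundle $\mathcal{N}^m(k)$ is trivial by Lemma~\ref{lemma:fiber}(a), so $\overline\sigma$ vanishes nowhere.
    We may therefore define a map of vector bundles
    \[
        \psi:\nu^*\Omega_S\longrightarrow\mathcal{N}^{-1},\qquad\psi(\alpha)=\frac{\overline{\iota_\alpha\sigma}}{m\,\overline{\sigma}}.
    \]
    By Euler's identity, $\psi$ is the identity on the subbundle $\mathcal{N}^{-1}\subset\nu^*\Omega_S$, which is the annihilator of $\Lambda$.

    Let $d\nu^*:\nu^*\Omega_S\to\Omega_\Gamma$ be the pullback of forms, and set $w=d\nu^*\circ\psi$.
    The form $\beta_i=d\nu^*\big(\overline{\tau}_i/m\overline{\sigma}\big)$ is regular on $\Gamma_i=\nu^{-1}(V_i)$, and \eqref{eq:coboundary} gives
    \begin{equation}\label{eq:beta}
        w\big(d\log(x_j/x_i)\big)=\beta_j-\beta_i.
    \end{equation}

    We now compute the left-hand side in a second way.
    The difference $s=d\nu^*-w$ vanishes on $\mathcal{N}^{-1}$, so it is a section of $\Lambda\otimes\Omega_\Gamma$.
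    The constant vector field $\partial_y=\sum y_i\,\partial/\partial x_i$ is a section of $T_{\PP^3}(-1)$ that vanishes only at $y$ and points along the lines through $y$.
    It therefore restricts to a section of $\Lambda(-1)$ on $\Gamma$ that vanishes only at $c_1$ and $c_2$.
    We can thus write $s=\varphi\,\partial_y$, where $\varphi$ is a meromorphic section of $\Omega_\Gamma(1)$ that is regular away from $c_1$ and $c_2$.
    Since $\partial_y\log(x_j/x_i)=y_j/x_j-y_i/x_i$, we obtain
    \begin{equation}\label{eq:eta}
        w\big(d\log(x_j/x_i)\big)=\eta_j-\eta_i,\qquad\text{where}\qquad\eta_i=d\log\frac{x_i}{x_0}-\frac{y_i\,\varphi}{x_i}.
    \end{equation}
    By \eqref{eq:beta} and \eqref{eq:eta}, the forms $\eta_i-\beta_i$ glue to a meromorphic 1-form $\eta$ on $\Gamma$.
    On $\Gamma_i$ it has the same residues as $\eta_i$.

    The first term of $\eta_i$ contributes $-\ord_c(x_0)$ at each point $c\in\Gamma_i$.
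    Summed over $\Gamma$, these contributions give $-H\cdot\Gamma=-6$.

    The second term has poles on $\Gamma_i$ only at $c_1$ and $c_2$.
    Let $t$ be a local parameter at one of these points.
    By Lemma~\ref{lemma:fiber}(b), there is an index $j$ for which the affine coordinate $z=x_j/x_i-y_j/y_i$ restricts to $bt+O(t^2)$ with $b\neq0$.
    The same lemma shows that $d\nu^*$ kills $\mathcal{N}^{-1}$ at $t=0$.
    Hence $w$ vanishes there, and $s(dz)=(b+O(t))\,dt$.
    On the other hand, $\partial_yz=-(y_i/x_i)z$.
    Therefore
    \[
        -\frac{y_i\,\varphi}{x_i}=\frac{s(dz)}{z}=\big(1+O(t)\big)\frac{dt}{t},
    \]
    and each of $c_1,c_2$ contributes $1$.

    The residues of $\eta$ thus add up to $-6+2=-4$, contradicting the residue theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}(II)]
    By \eqref{ineq:weak}, we only need to exclude an operator $P\in D_k$ of horizontal order $m=3k$.
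    Let $a$ be the degree in $\lambda$ of its horizontal symbol, and let $\sigma=x_i^k\sigma_m(Q_{i,a})$ be the leading coefficient.
    This is a nonzero global section of $\sym^mT_S(k)$.
    The operators $Q_{i,a+1}$ have order at most $m-1$, so we may set $\tau_i=x_i^k\sigma_{m-1}(Q_{i,a+1})$.

    Modulo operators of order at most $m-2$, only the terms $s=0,1$ of \eqref{eq:transition} survive.
    Comparing coefficients of $\lambda^{a+1}$ gives
    \[
        h^kQ_{j,a+1}\equiv Q_{i,a+1}+\delta(Q_{i,a}).
    \]
    Taking symbols and using \eqref{eq:symbol delta}, we obtain \eqref{eq:coboundary}.
    This contradicts Proposition~\ref{prop:obstruction}.
\end{proof}

\section{Lifting Tensors to Differential Operators}\label{sec:lifting}
We now show that the obstruction disappears three steps away from the boundary ray.
Fix $k\in\Z$ and $m\geq0$.
For $-1\leq n\leq m$, let $\F^n$ be the sheaf on $S$ whose sections over an open set $V$ are the operators on $q^{-1}(V)$ of degree $k$, order at most $m$, and horizontal order at most $n$.
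Then $\F^{-1}=0$, and for $0\leq n\leq m$ the horizontal symbol gives an exact sequence
\begin{equation}\label{seq:filtration}
    0\longrightarrow\F^{n-1}\longrightarrow\F^n\longrightarrow\G^n\longrightarrow0,\qquad\G^n=\bigoplus_{a=0}^{m-n}\lambda^a\cdot\sym^nT_S(k).
\end{equation}
A section of $\G^m=\sym^mT_S(k)$ lifts to an operator exactly when its image in $H^1(S,\F^{m-1})$ is zero.

We cannot simply prove that the groups $H^1(S,\G^n)$ vanish, because $n\zeta+kH$ is negative on the components of $Z$ when $n>k$.
Instead, we show that there is no obstruction near any of the 27 lines, and that in the relevant range the neighborhoods of the lines detect every cohomology class.
All neighborhoods below are Zariski open.

\subsection{Lifting Near a Line}
The neighborhood of a $(-1)$-curve is modeled on a toric surface, and the next lemma is the usual lifting of symbols for a quotient by a torus (cf. \cite{Mus87}).

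\begin{lemma}\label{lemma:local}
    Let $\ell\subset S$ be a line and let $0\leq n\leq m$.
    Every section of $\G^n$ on a neighborhood of $\ell$ lifts to a section of $\F^n$ on a possibly smaller neighborhood of $\ell$.
\end{lemma}
\begin{proof}
    It suffices to lift a section $\sigma$ of $\sym^nT_S(k)$ to an operator $P$ of degree $k$ and order at most $n$, since then $P\theta^a$ lifts $\lambda^a\sigma$.

    Let $b:S\to S'$ contract $\ell$ to a smooth point $o$.
    Since $b$ is proper, we may assume that $\sigma$ is defined on $V=b^{-1}(V')$, with $V'$ an affine neighborhood of $o$.
    After shrinking $V'$, there is an \'etale map $V'\to\A^2$ for which $o$ is the only preimage of the origin.
    Then $K_{S'}$ is trivial on $V'$, so $\O_V(1)=\O_V(-K_S)\cong\O_V(-\ell)$.

    Consider the map $\A^3\to\A^2$ given by $(u_1,u_2,v)\mapsto(u_1v,u_2v)$, where $u_1,u_2$ have degree $1$ and $v$ has degree $-1$.
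    The complement of $\{u_1=u_2=0\}$ is the $\Gm$-torsor over the blow-up of $\A^2$ at the origin whose functions of degree one are the sections of the ideal of the exceptional curve.
    It follows that there is an equivariant isomorphism
    \[
        q^{-1}(V)\cong W\setminus\{u_1=u_2=0\},\qquad\text{where}\qquad W=V'\times_{\A^2}\A^3.
    \]
    The variety $W$ is affine and \'etale over $\A^3$.
    In the fiber coordinates $\xi_1,\xi_2,\omega$ of $T^*W$ dual to $u_1,u_2,v$, the symbol of $\theta$ is
    \[
        \mu=u_1\xi_1+u_2\xi_2-v\omega.
    \]
    The fivefold $\Sigma=\{\mu=0\}\subset T^*W$ is \'etale over a quadric cone of rank 6, so it is normal.
    Its subset $\{u_1=u_2=0\}$ also satisfies $v\omega=0$, and therefore has dimension 3.

    The section $\sigma$ is a regular function on the complement of this subset, of degree $n$ along the fibers and of degree $k$ for the action of $\Gm$.
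    By normality it extends to $\Sigma$, and then to the affine variety $T^*W$.
    Since $\mu$ is bihomogeneous, we can choose the extension to have the same two degrees as $\sigma$.
    As $W$ is smooth and affine, this extension is the symbol of an operator of order at most $n$ on $W$.
    The component of degree $k$ of that operator is the required $P$.
\end{proof}

\subsection{A Vanishing Theorem and the Global Lift}
For a sheaf $\F$ on $S$, let
\[
    H^1_\circ(\F)\subseteq H^1(S,\F)
\]
be the subspace of classes that, for each of the 27 lines $\ell$, restrict to zero on some neighborhood of $\ell$.
We will use the Kawamata--Viehweg vanishing theorem \cite[Theorem 4.3.1]{Laz04}: if $M$ is a divisor on a smooth projective variety $Y$ and $M-K_Y$ is nef and big, then $H^i(Y,\O(M))=0$ for $i>0$.

\begin{prop}\label{prop:vanishing}
    If $0\leq n\leq3k-4$, then $H^1_\circ(\sym^nT_S(k))=0$.
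\end{prop}
\begin{proof}
    Since $H^1(S,\O_S(k))=0$, we may assume $n\geq1$.
    The hypothesis forces $k\geq2$.
    Set
    \[
        e=\max\Big(0,\Big\lceil\frac{n-k}{2}\Big\rceil\Big),\qquad L=n\zeta+kH,\qquad M=L-eE,
    \]
    and note that $e\leq k-2$.
    By Proposition~\ref{prop:residual},
    \[
        M-K_Y=aA+(e+1)B+cH,\qquad\text{where}\qquad a=n-3e-1,\quad c=k-n+2e.
    \]
    The choice of $e$ gives $c\geq0$, and $a+c=k-e-1\geq1$.
    If $e=0$, then $a=n-1\geq0$.
    If $e>0$, then $c\leq1$, and again $a\geq0$.
    As $A$, $B$, and $H$ are nef, so is $M-K_Y$.
    It is also big, because Lemma~\ref{lemma:fiber}(a) gives
    \[
        (M-K_Y)^3\geq3B^2\cdot(aA+cH)=9(4a+6c)>0.
    \]
    Hence $H^1(Y,\O(M))=0$.
    Since the divisors $E_\ell$ are disjoint, it follows that the restriction map
    \begin{equation}\label{eq:injection}
        H^1(Y,\O(L))\longrightarrow\bigoplus_\ell H^1\big(eE_\ell,\O(L)|_{eE_\ell}\big)
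    \end{equation}
    is injective. When $e=0$, its target is zero.

    For every open $V\subseteq S$ we have $H^1(V,\sym^nT_S(k))\cong H^1(p^{-1}(V),\O(L))$, compatibly with restriction.
    If $V$ contains $\ell$, then $p^{-1}(V)$ contains the scheme $eE_\ell$.
    So a class in $H^1_\circ(\sym^nT_S(k))$ lies in the kernel of \eqref{eq:injection} and must be zero.
\end{proof}

\begin{thm}\label{thm:lifting}
    If $0\leq m\leq3k-3$, then every section of $\sym^mT_S(k)$ is the horizontal symbol of an operator in $D_k$ of order at most $m$.
\end{thm}
\begin{proof}
    For a line $\ell$, write $H^i(\ell^+,\F)=\varinjlim H^i(V,\F)$, where $V$ runs over the neighborhoods of $\ell$.
    These groups fit into long exact sequences.
    By Lemma~\ref{lemma:local}, the map $H^0(\ell^+,\F^n)\to H^0(\ell^+,\G^n)$ is surjective, and hence
    \begin{equation}\label{eq:local injection}
        H^1(\ell^+,\F^{n-1})\longrightarrow H^1(\ell^+,\F^n)
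    \end{equation}
    is injective for $0\leq n\leq m$.

    We claim that $H^1_\circ(\F^n)=0$ for $-1\leq n\leq m-1$.
    This is clear for $n=-1$, and we proceed by induction.
    Let $\gamma\in H^1_\circ(\F^n)$.
    Its image in $H^1(S,\G^n)$ lies in $H^1_\circ(\G^n)$, which vanishes by Proposition~\ref{prop:vanishing} because $n\leq3k-4$.
    By \eqref{seq:filtration}, $\gamma$ comes from a class $\gamma'\in H^1(S,\F^{n-1})$.
    The injectivity of \eqref{eq:local injection} shows that $\gamma'\in H^1_\circ(\F^{n-1})=0$, which proves the claim.

    Now let $\sigma$ be a global section of $\G^m=\sym^mT_S(k)$.
    It lifts near each line by Lemma~\ref{lemma:local}, so its image in $H^1(S,\F^{m-1})$ belongs to $H^1_\circ(\F^{m-1})=0$.
    Therefore $\sigma$ lifts to a global section of $\F^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orders}(III)]
    The bundle $\sym^{3k-3}T_S(k)$ has a nonzero section by Theorem~\ref{thm:cone}.
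    Its lift in Theorem~\ref{thm:lifting} has horizontal order exactly $3k-3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Let $F^nD$ be the span of the homogeneous operators of horizontal order at most $n$.
    By \eqref{eq:subadditive} and Theorem~\ref{thm:orders}, this filtration satisfies the hypotheses of Lemma~\ref{lemma:criterion}.
    So $D$ is not a finitely generated algebra, and $D_+$ is not finitely generated as a left or right ideal.

    The ring $D(R_\m)$ is the Ore localization of $D$ at $R\setminus\m$ (see \cite[Chapter 15]{MR01}).
    The elements of $R\setminus\m$ are invertible in the ring $\widehat{D}=\prod_{k\geq0}D_k$, so the inclusion $D\subset\widehat{D}$ factors through $D(R_\m)$.
    Suppose that $D(R_\m)$ is left Noetherian.
    Then its left ideal generated by $D_+$ is generated by finitely many homogeneous elements $P_1,\dots,P_s\in D_+$.
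    Each homogeneous $P\in D_+$ can thus be written $P=\sum G_iP_i$ with $G_i\in\widehat{D}$.
    Taking the components of degree $\deg P$ shows that the $P_i$ generate $D_+$ as a left ideal of $D$, a contradiction.
    The argument for right ideals is the same.
\end{proof}

\section{Further Examples}\label{sec:examples}
We finish by applying Lemma~\ref{lemma:criterion} to two other algebras attached to $S$.

\subsection{The Algebra of Symbols}
For the Fermat cubic, Corollary~\ref{cor:kernel} concerns the derivation
\[
    x_0^2\frac{\partial}{\partial a_0}+x_1^2\frac{\partial}{\partial a_1}+x_2^2\frac{\partial}{\partial a_2}+x_3^2\frac{\partial}{\partial a_3}
\]
of the ring $\C[x_0,\dots,x_3,a_0,\dots,a_3]/(x_0^3+x_1^3+x_2^3+x_3^3)$.
The proof is the same for every smooth cubic.

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
    The map $U\times\A^4\to T^*U$ sending $(x,a)$ to $\sum a_i\,dx_i$ is a surjection of vector bundles whose kernel is spanned by $\nabla f$.
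    The ring of regular functions on $U\times\A^4$ is $R[a_0,\dots,a_3]$.
    So the kernel of the derivation is $H^0(T^*U,\O)$.
    Restriction to $\{\mu=0\}$ is a homomorphism of bigraded algebras
    \[
        H^0(T^*U,\O)\longrightarrow\bigoplus_{m,k}H^0(S,\sym^mT_S(k)),
    \]
    and it is enough to show that its image $\mathcal{B}$ is not finitely generated.

    By Theorem~\ref{thm:cone}, $\mathcal{B}$ vanishes in bidegree $(m,k)$ when $m>3k$.
    By Theorems~\ref{thm:cone} and~\ref{thm:lifting}, it is nonzero in bidegree $(3k-3,k)$ for all $k\geq1$.
    Consider a function on $T^*U$ of bidegree $(3k,k)$ with $k\geq1$, and let $\sigma$ be its restriction.
    Over $V_i$, a covector on $U$ can be written as $\alpha_i+\mu\,dx_i/x_i$ with $\alpha_i\in\Omega_S$, and the function has an expansion
    \[
        \sigma(\alpha_i)+\mu\,\tau_i(\alpha_i)+O(\mu^2).
    \]
    Since $\alpha_i=\alpha_j+\mu\,d\log(x_j/x_i)$, the $\tau_i$ satisfy \eqref{eq:coboundary}.
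    Proposition~\ref{prop:obstruction} forces $\sigma=0$.
    Thus Lemma~\ref{lemma:criterion} applies to $\mathcal{B}$, graded by $k$ and filtered by $m$.
\end{proof}

\subsection{Isolated Singularities of Higher Dimension}

\begin{proof}[Proof of Corollary~\ref{cor:higher}]
    Let $T=\PP^{N-3}$, and let $R'$ be the anticanonical ring of the Fano manifold $S\times T$.
    The cone $\spec R'$ is normal of dimension $N$, is smooth away from its vertex, and is Gorenstein and canonical \cite[Section 3.1]{Kol13}.
    As in \Cref{sec:operators}, $D(R')$ is the ring of global operators on the punctured cone $U'$.

    Let $V\subseteq T$ be a nonempty affine open set on which $-K_T$ is trivial.
    A trivialization identifies the part of $U'$ over $S\times V$ with $U\times V$.
    Restriction then gives an injective homomorphism of graded algebras
    \[
        D(R')\hookrightarrow D\otimes D(\O(V)),
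    \]
    where the second factor lies in degree zero.
    Let $F^n$ be the preimage of $F^nD\otimes D(\O(V))$.
    Parts (I) and (II) of Theorem~\ref{thm:orders} show that $D(R')$ is nonnegatively graded, that $D(R')_0\subseteq F^0$, and that $D(R')_k\subseteq F^{3k-1}$ for $k\geq1$.

    Now choose $P\in D_k$ of horizontal order $3k-3$ and a nonzero section $s\in H^0(T,\O(-kK_T))$, represented on each such $V$ by a function $s_V$.
    Changing the trivialization by a unit $g$ rescales the factor $U$ by $g$.
    This multiplies $P\otimes1$ by $g^k$, since $P$ has degree $k$ and involves no derivatives along $V$, and it multiplies $s_V$ by $g^{-k}$.
    The operators $P\otimes s_V$ therefore glue to an element of $D(R')_k$, and this element is not in $F^{3k-4}$.
    The conclusion follows from Lemma~\ref{lemma:criterion}.
\end{proof}

\end{document}
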